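\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\G}{\Gamma}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\BC}{\mathrm{BC}}
\newcommand{\GP}{\mathrm{GP}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{assumption}[theorem]{Assumption}

\begin{document}

\begin{center}
{\Large\bf Hamilton cycles in graphs admitting an abelian group with two orbits}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\hrule
\begin{abstract}
We determine all hamiltonian members of the class of connected regular graphs that admit a semiregular abelian group of automorphisms with two orbits. Every such graph is hamiltonian, except for $K_2$ and the generalized Petersen graphs $\GP(n,2)$ with $n\equiv 5\pmod 6$. No restriction is placed on the order or the valency. It follows that every connected Cayley graph of order at least $3$ on a group with an abelian subgroup of index $2$ is hamiltonian. This includes the long-standing case of the dihedral groups, for which we also obtain the directed version. The theorem also proves the conjecture of Bonvicini, Pisanski and \v Zitnik on Hamilton cycles in bicirculants.
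\end{abstract}
\hrule

\section{Introduction}
\label{sec:intro}

All groups and graphs considered here are finite, and graphs are simple. The notation is explained in Section~\ref{sec:prelim}.

Alspach and \v Sparl~\cite{AS} classified the cubic vertex-transitive graphs with an invariant $2$-factor of alternating cycle quotient type. In these graphs the cycles of the $2$-factor are arranged in a ring, and the vertices of each cycle are joined alternately to the next and to the previous cycle. Their family is a common generalization of the generalized Petersen graphs and the honeycomb toroidal graphs. These two classical families owe much of their prominence to Hamilton cycles, in particular to the question of Lov\'asz on vertex-transitive graphs and the related conjecture that connected Cayley graphs of order at least $3$ are hamiltonian. They also share a second feature: each of their members admits a semiregular abelian group of automorphisms with two orbits. This leads to the following problem.

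\begin{problem}
\label{pro:main}
Determine which connected regular graphs admitting a semiregular abelian group of automorphisms with two orbits are hamiltonian.
\end{problem}

Several special cases have a long history. Alspach~\cite{Als83} solved the problem for the generalized Petersen graphs, and Bonvicini and Pisanski~\cite{BP} extended his result to the $I$-graphs. The cubic Cayley graphs on dihedral groups were settled by Alspach and Zhang~\cite{AZ}, and the honeycomb toroidal graphs by Yang, Evans, Lai and Megson~\cite{YELM}.

The best known special case is that of Cayley graphs of arbitrary valency on dihedral groups. Together with its directed version it goes back to Holszty\'nski and Strube~\cite{HS} and Witte~\cite{Wit}. Alspach, Chen and Dean~\cite{ACD} settled it, for all generalized dihedral groups, when the order is divisible by $4$. The case of twice an odd order has resisted for more than forty years; see the account in~\cite{Als21}. When the abelian group is cyclic, the graphs of Problem~\ref{pro:main} are called \emph{bicirculants}. Bonvicini, Pisanski and \v Zitnik~\cite{BPZ1,BPZ2} conjectured that $K_2$ and the exceptions found in~\cite{Als83} are the only connected nonhamiltonian bicirculants. They proved this, among other cases, when each vertex has at most two neighbors in the other orbit, and when the orbit length has at most three prime divisors.

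In this paper we solve Problem~\ref{pro:main} completely. We show that the only nonhamiltonian examples are $K_2$ and the graphs $\GP(n,2)$ with $n\equiv5\pmod 6$ (see Theorem~\ref{the:main}). This proves the bicirculant conjecture. It also proves the conjecture on Cayley graphs for every group with an abelian subgroup of index $2$ (see Corollary~\ref{cor:cayley}). Examples are the dihedral, dicyclic and semidihedral groups, their direct products with abelian groups, and the wreath products $A\wr\ZZ_2$ with $A$ abelian. Finally, every connected Cayley digraph on a generalized dihedral group has a directed Hamilton cycle (see Corollary~\ref{cor:directed}).

The route to the dihedral case proposed in~\cite{Als21} is to prove that honeycomb toroidal graphs with an odd number of cycles are Hamilton-laceable. We avoid that question. The graphs that remain to be treated contain many cubic subgraphs of alternating cycle quotient type that do not come from subgroups. Even when the abelian group has odd order, one of them has an \emph{even} number of cycles, so that~\cite{ACD} applies to it, and the rest of the graph can be covered by one path. This is done in Section~\ref{sec:haar}. Sections~\ref{sec:cells} and~\ref{sec:I} deal with edges inside the orbits, and Section~\ref{sec:main} assembles the classification.

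\section{Preliminaries}
\label{sec:prelim}

Throughout, $A$ is an abelian group, written additively. Let $R,S,T\subseteq A$, where $R=-R$, $T=-T$, $0\notin R\cup T$ and $0\in S$. The graph $\BC(A;R,S,T)$ has \emph{outer vertices} $u_x$ and \emph{inner vertices} $v_x$, where $x\in A$. Its edges are the
\[
\text{\emph{outer edges} } u_xu_{x+r}\ (r\in R),\qquad
\text{\emph{spokes} } v_xu_{x+s}\ (s\in S),\qquad
\text{\emph{inner edges} } v_xv_{x+t}\ (t\in T).
\]
The graphs of Problem~\ref{pro:main} are precisely those for which $|R|=|T|$ and $A=\la R,S,T\ra$. From now on $\G$ denotes such a graph. Exchanging the names of the two orbits exchanges $R$ with $T$ and replaces $S$ by $-S$, and we use this symmetry freely. Adding $a\in A$ to all subscripts is an automorphism, and the image of a vertex or subgraph $X$ is written $X+a$.

We name two special cases. The \emph{Haar graph} $H(A;S)$ is $\BC(A;\emptyset,S,\emptyset)$. It is a bipartite Cayley graph on the generalized dihedral group over $A$. If $A=\la r,t\ra$, where $r$ and $t$ have order at least $3$, then $I(A;r,t)$ is the cubic graph $\BC(A;\{\pm r\},\{0\},\{\pm t\})$. Thus $\GP(n,k)=I(\ZZ_n;1,k)$. We call $I(A;r,t)$ \emph{exceptional} if $|A|\equiv5\pmod6$ and either $t=\pm2r$ or $r=\pm2t$. In that case each of $r$ and $t$ generates $A$, and the graph is isomorphic to $\GP(|A|,2)$.

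We use four known results.

\begin{theorem}[\cite{Als83,BP}]
\label{the:cyclicI}
If $A$ is cyclic, then $I(A;r,t)$ is hamiltonian if and only if it is not exceptional.
\end{theorem}

\begin{theorem}[\cite{YELM}, see also~\cite{Als21}]
\label{the:HTG}
Every honeycomb toroidal graph, and so every connected cubic graph $H(A;S)$, is hamiltonian.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.8]{ACD}}]
\label{the:ACD}
If $|A|$ is even, $|S|\ge3$ and $A=\la S\ra$, then $H(A;S)$ has a Hamilton path from any outer vertex to any inner vertex.
\end{theorem}

\begin{theorem}[\cite{CQ}]
\label{the:CQ}
In a connected nonbipartite Cayley graph of valency at least $3$ on an abelian group, any two vertices are the ends of a Hamilton path.
\end{theorem}

A subgroup $A_0\le A$ is \emph{good} if $S\subseteq A_0$ and the subgraph of $\G$ induced on $\{u_x,v_x\colon x\in A_0\}$ has a Hamilton cycle with at least two outer edges. The next lemma rests on a standard way of joining cycles, which is also used in~\cite{BPZ2}.

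\begin{lemma}
\label{le:good}
If $A$ has a good subgroup, then $\G$ is hamiltonian.
\end{lemma}

\begin{proof}
Let $A_0$ be a good subgroup of largest order, with corresponding cycle $C$, and suppose that $A_0\ne A$. Counting valencies shows that $C$ has equally many outer and inner edges. By symmetry we may therefore assume that there is an $r\in R\setminus A_0$. Let $m$ be its order modulo $A_0$, and let $e_0,e_1$ be two outer edges of $C$. For $i=0,\ldots,m-2$ let $e=e_{i\bmod 2}$, delete the edges $e+ir$ and $e+(i+1)r$, and join their corresponding ends by two outer edges. This merges the cycles $C+ir$, $0\le i<m$, into one cycle. So $\la A_0,r\ra$ is good, a contradiction.
\end{proof}

\section{The Haar graphs}
\label{sec:haar}

Let $D(A;S)$ be the set of all $d\in A$ such that $H(A;S)$ has a Hamilton path from $u_0$ to $v_d$. If $|A|\ge2$ and $-s\in D(A;S)$ for some $s\in S$, then $H(A;S)$ is hamiltonian. We carry the property $D(A;S)+D(A;S)=A$ through an induction.

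Let $0\ne a\in S$. Each coset of $\la a\ra$ carries a cycle $(u_x,v_x,u_{x+a},v_{x+a},\ldots)$, which we call a \emph{ring}. A path entering a ring at $u_x$ can cover it and end at either $v_x$ or $v_{x-a}$. We then say that it \emph{sweeps} the ring. The first lemma uses the vertical fills of~\cite{Als21}.

\begin{lemma}
\label{le:half}
Let $B=\la a,b\ra$, where $a\ne0$ and $n=|B:\la a\ra|$ is odd and at least $3$. Then $D(B;\{0,a,b\})$ meets more than half of the cosets of $\la a\ra$ in $B$.
\end{lemma}

\begin{proof}
Let $C_i$ be the ring on $ib+\la a\ra$, where $0\le i<n$. Let $U$ be a nonempty set of outer vertices of $C_i$, where $i\le n-2$. From each $u_x\in U$ go forward along $C_i$ to the vertex $v_{x'-a}$ just before the next member $u_{x'}$ of $U$. Cross to $u_{x'-a+b}$ and go backward along $C_{i+1}$ to $v_{x-a+b}$. These paths partition the vertices of the two rings, and the end of the path starting at $u_x$ does not depend on the other members of $U$.

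Let $j\le n-2$ be odd and let $0\neq y\in\la a\ra$. Repeating this construction on consecutive pairs of rings, we cover $C_0,\ldots,C_j$ by two disjoint paths starting at $u_0$ and $u_y$. The end of the first does not depend on $y$. Extend the first path by sweeping $C_{j+1},\ldots,C_{n-1}$ and then stepping into $C_0$. The two ways of sweeping $C_{n-1}$ lead to different outer vertices of $C_0$, so we can arrive at a vertex other than $u_0$. Taking this vertex as $u_y$, we obtain a Hamilton path from $u_0$ to an inner vertex of $C_j$.

Sweeping all the rings in turn gives such a path for $j=n-1$ as well. This accounts for $(n+1)/2$ cosets.
\end{proof}

The following proposition is the key step of this section.

\begin{proposition}
\label{pro:base}
Let $A=\la a,b,c\ra$ have odd order, where $0<\la a\ra<\la a,b\ra<A$, and let $S=\{0,a,b,c\}$ and $D=D(A;S)$. Then $H(A;S)$ is hamiltonian and $D+D=A$.
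\end{proposition}

\begin{proof}
Let $B=\la a,b\ra$, $n=|B:\la a\ra|$ and $m=|A:B|$. Both indices are odd and at least $3$. Identify the rings with the elements of $Q=A/\la a\ra$, and consider the digraph on $Q$ with arcs $x\to x+b$ and $x\to x+c$. Each arc corresponds to a perfect matching from the inner vertices of one ring to the outer vertices of another. We first partition $Q$ into a directed cycle $Z$ of even length and a directed path $P$.

Computing in $Q$, define $\lambda\in\{0,\ldots,n-1\}$ by $\lambda b=m(c-b)$. Set
\[
(\delta_0,\delta_1,\delta_2)=
\begin{cases}
(\lambda,0,0)&\text{if $\lambda$ is odd},\\
(\lambda,n-\lambda,\lambda)&\text{if $\lambda$ is even and positive},\\
(1,n-1,0)&\text{if $\lambda=0$},
\end{cases}
\]
and set $\delta_i=0$ for $3\le i<m$. Then $0\le\delta_i<n$, and $\delta=\sum\delta_i$ is odd and congruent to $\lambda$ modulo $n$. Let $z_0=\delta_0b$ and $z_{i+1}=z_i-(\delta_i+1)b+c$. Then $z_m-z_0=m(c-b)-\delta b=0$. Hence the directed paths
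\[
z_i,\ z_i+b,\ \ldots,\ z_i+(n-\delta_i-1)b\qquad(0\le i<m)
\]
are joined by $c$-arcs into a directed cycle $Z$. It has even length $L=mn-\delta$, meets every coset of $\la b\ra$, and contains $-b$.

The vertices of $z_i+\la b\ra$ outside $Z$ are $z_i-\delta_ib,\ldots,z_i-b$. If $\delta_{i+1}>0$, then $\delta_i+\delta_{i+1}=n$, and so $(z_i-b)+c=z_{i+1}-\delta_{i+1}b$. The vertices outside $Z$ therefore form a directed path $P$. It starts at $0$, and its last vertex has a $b$-arc into $Z$.

The rings of $Z$, together with the matchings given by the arcs of $Z$, form a cubic subgraph $\Lambda$ of alternating cycle quotient type. To identify it, lift one traversal of $Z$ to a sequence $\sigma_0,\ldots,\sigma_L$ in $A$ with steps $b$ and $c$. Then $w=\sigma_L-\sigma_0\in\la a\ra$. Let
\[
A^*=(\la a\ra\times\ZZ)/\la(-w,L)\ra .
\]
Replacing each subscript $(x,i)$, $0\le i<L$, by $x+\sigma_i$ is an isomorphism from the connected graph $H(A^*;\{0,(a,0),(0,1)\})$ to $\Lambda$. As $|A^*|=L|\la a\ra|$ is even, Theorem~\ref{the:ACD} applies to $\Lambda$.

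Start at $u_0$, sweep the rings of $P$ in order, step into $\Lambda$, and finish with a Hamilton path of $\Lambda$ to an arbitrary inner vertex. This shows that $D$ contains every coset of $\la a\ra$ that belongs to $Z$. In particular $-b\in D$, so $H(A;S)$ is hamiltonian.

Finally, let $J\subseteq B/\la a\ra$ be the image of $D(B;\{0,a,b\})$. By Lemma~\ref{le:half} we have $J+J=B/\la a\ra$. Traversing the $m$ translates of $H(B;\{0,a,b\})$ one after another, we see that $D$ meets every coset of $\la a\ra$ in $(m-1)c+B$. Given $x\in A$, choose a coset $z+\la a\ra$ of $Z$ such that $x-z\in(m-1)c+B$, and choose $d\in D\cap(x-z+\la a\ra)$. Then $x-d\in z+\la a\ra\subseteq D$, so $x\in D+D$.
\end{proof}

The induction step is a variant of the layer-by-layer method of~\cite{CQ,ACD}, with a weaker hypothesis on the layers.

\begin{proposition}
\label{pro:step}
Let $0\in S'$, let $B=\la S'\ra\ne0$, and suppose that $D'=D(B;S')$ satisfies $D'+D'=B$. Let $A=\la B,s\ra$ with $m=|A:B|\ge3$, and let $S=S'\cup\{s\}$ and $D=D(A;S)$. Then $H(A;S)$ is hamiltonian and $D+D=A$.
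\end{proposition}

\begin{proof}
Consider the layers $L_i=H(B;S')+is$, where $0\le i<m$. Since $D'+D'=B$, any two or more consecutive layers can be covered by a path from any outer vertex of the first to any inner vertex of the last. Hence $(m-1)s+B\subseteq D$. In particular $-s\in D$, and $H(A;S)$ is hamiltonian.

Let $0\le j\le m-3$ and $0\ne y\in B$. We cover $L_0,\ldots,L_j$ by two disjoint paths, the first starting at $u_0$ and the second at $u_y$. Suppose they enter $L_i$ at distinct vertices $u_x$ and $u_{x'}$, respectively. Choose any $d\in D'$, take a Hamilton path of $L_i$ from $u_x$ to $v_{x+d}$, and delete the edge preceding $u_{x'}$. The two pieces extend our two paths, and the second now ends at $v_{x+d}$. Their ends are distinct inner vertices, so they can enter the next layer at distinct outer vertices.

After $L_j$, extend the first path through the layers $L_{j+1},\ldots,L_{m-1}$, of which there are at least two, to $v_{y-s}$, and join it to $u_y$. We obtain a Hamilton path starting at $u_0$. As the choice of $d$ in $L_j$ was free, $D\supseteq x_j+D'$ for some $x_j\in js+B$.

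Thus $D$ contains the coset $-s+B$ and meets every coset of $B$, except perhaps $(m-2)s+B$. So $D+D$ contains every coset, except perhaps $(m-3)s+B$. This last coset equals $(x_0+D')+(x_{m-3}+D')$.
\end{proof}

\begin{theorem}
\label{the:haar}
If $A=\la S\ra\ne0$, then $H(A;S)$ is hamiltonian.
\end{theorem}

\begin{proof}
If $|S|=2$, the graph is a cycle. If $|S|\ge3$ and $|A|$ is even, apply Theorem~\ref{the:ACD} to two adjacent vertices. If $|A|$ is odd, choose $a_1,\ldots,a_k\in S$ such that
\[
0<\la a_1\ra<\la a_1,a_2\ra<\cdots<\la a_1,\ldots,a_k\ra=A.
\]
All indices in this chain are at least $3$. The spanning subgraph $H(A;\{0,a_1,\ldots,a_k\})$ is a cycle if $k=1$. It is hamiltonian by Theorem~\ref{the:HTG} if $k=2$, and by Propositions~\ref{pro:base} and~\ref{pro:step} if $k\ge3$.
\end{proof}

\section{The graphs with at least two spokes at each vertex}
\label{sec:cells}

In this section $|S|\ge2$ and $B=\la S\ra$. The components of the subgraph formed by the spokes are called \emph{cells}. They are the translates of $H(B;S)$, and we identify them with the cosets of $B$. By Theorem~\ref{the:haar} every cell has a Hamilton cycle, on which outer and inner vertices alternate. Our task is to join these cycles while knowing nothing else about them.

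We first dispose of two degenerate situations. The construction for the first is taken from~\cite{BPZ2}, where it is given for cyclic groups.

\begin{lemma}
\label{le:chords}
If $r\in R\setminus B$ and $T\subseteq B$, then $\la B,r\ra$ is good.
\end{lemma}

\begin{proof}
Let $m$ be the order of $r$ modulo $B$. Orient a Hamilton cycle $C$ of the cell $B$, and write $w^+$ and $w^-$ for the successor and predecessor of $w$. For any inner edge $vv'$ on $V(C)$, the graph $C\cup vv'$ has a Hamilton path with ends $v^+,v'^+$ and one with ends $v^-,v'^-$. If $m=2$, we join one of these paths to its translate by $r$, using two outer edges.

If $m\ge3$, then $|T|=|R|\ge2$. So there are inner edges $vv'$ and $vv''$, with $v,v',v''$ in this order on $C$. Let $U_0=\{v^+,v'^+\}$ and $U_1=\{v^-,v''^-\}$. The two paths
\[
(v^+,\ldots,v',v,v'',\ldots,v^-)\quad\text{and}\quad(v'^+,\ldots,v''^-)
\]
partition $V(C)$, and each joins $U_0$ to $U_1$. Use their translates in the cells $ir+B$, $1\le i\le m-2$. For $0\le i\le m-2$ join $U_{i\bmod2}+ir$ to $U_{i\bmod2}+(i+1)r$ by two outer edges. Hamilton paths of the kind above in the first and the last cell complete the cycle.
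\end{proof}

\begin{lemma}
\label{le:parallel}
If $r\in R\setminus B$, $t\in T$ and $t-r\in B$, then $\la B,r\ra$ is good.
\end{lemma}

\begin{proof}
Let $m$ be the order of $r$ modulo $B$.

\smallskip\noindent
{\sc Case 1:} $m$ is even.\\
Let $h=(m/2)(r+t)\in B$, let $U=\{v_x\colon x\in\la h\ra\}$, and orient a Hamilton cycle $C$ of the cell $B$. From each $v_x\in U$ go forward along $C$ to the vertex just before the next member of $U$. Cross to $C+r$ by an outer edge, go backward to $v_{x+r}$, and cross to $v_{x+r+t}$. Take the translates of these paths by $i(r+t)$, where $0\le i<m/2$. Together they cover all $m$ cells and lead from each $v_x\in U$ to $v_{x+h}$, so they form one cycle. It has $(m/2)|U|$ outer edges, which is enough unless $m=2$ and $t=-r$. In that case the two cells span a prism over the even cycle $C$, and we take a Hamilton cycle of this prism that uses all its rungs.

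\smallskip\noindent
{\sc Case 2:} $m$ is odd.\\
We start with a Hamilton cycle of one cell and add two cells at a time. Suppose that the current cycle contains an edge $uv$, with $u$ outer, of a Hamilton cycle $C$ of the last cell covered. Orient $C+r$ so that $v+r$ follows $u+r$, and let $u'$ be the successor of $v+t$. Replace $vu$ by the path
\[
(v,\ v+t,\ldots,v+r,\ v+r+t,\ldots,u'+r,\ u',\ldots,u+r,\ u).
\]
Its three dotted parts run backward along $C+r$, around the whole of $C+2r$, and forward along $C+r$, respectively. It covers the next two cells, has two outer edges, and contains edges of $C+2r$. So the step can be repeated.
\end{proof}

For the rest of the section we work in the following setting.

\begin{assumption}
\label{ass:cells}
We have $r\in R$ and $t\in T$, and none of $r$, $t$, $r+t$, $r-t$ lies in $B$. We let $Q=\la B,r,t\ra/B$.
\end{assumption}

The edges $u_xu_{x+r}$ and $v_xv_{x+t}$ are called \emph{links}. A \emph{tour} is a cycle $W$ whose vertex set is a union of cells, called the \emph{used} cells, together with a Hamilton cycle $C_X$ of each used cell $X$, such that every edge of $W$ is a link or lies on some $C_X$. The edges of $C_X$ outside $W$ are \emph{lost} by $X$. A vertex of $W$ is \emph{intact} if it lies on no lost edge, and then it lies on no link of $W$. Two spokes of $W$ have the same \emph{sense} if $W$ can be oriented so that both run from the inner to the outer vertex. The two edges of $W$ at an intact vertex have opposite senses.

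By Assumption~\ref{ass:cells} the cells $X$, $X+r$, $X+t$, $X+r+t$ are distinct. We call them a \emph{block} and picture them as a $2\times2$ square, with $r$ pointing right and $t$ pointing up.

\begin{construction}
\label{cons:moves}
Each of the following moves extends a tour to the unused cells of a block. Dots stand for a passage around the whole of a new cell, along the indicated cycle with one edge omitted. The letters $u$ and $v$ denote outer and inner vertices.

\smallskip\noindent
\emph{Move I.} Suppose that $X$ is the only used cell of the block, and let $uv$ be an edge of $C_X\cap W$. Give the three new cells the corresponding translates of $C_X$, and replace $uv$ by
\[
(u,\ u+r,\ldots,v+r,\ v+r+t,\ldots,u+r+t,\ u+t,\ldots,v+t,\ v).
\]
In the \emph{twisted} form of the move we replace $u+r+t$ and $u+t$ by $u'+r+t$ and $u'+t$, where $u'$ is the other neighbor of $v$ on $C_X$. This reverses the direction in which $C_{X+t}$ is traversed, and changes nothing outside $X+t$ and $X+r+t$.

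\smallskip\noindent
\emph{Move II.} Suppose that the used cells of the block are $X$ and $X+t$. Let $v$ be an inner vertex of $X$ such that one of $v$ and $v+t$ is intact and the other lies on at most one lost edge. Choose spokes $vu$ and $(v+t)u'$ of $W$ of the same sense. This is possible because we can choose last at an intact vertex; if both are intact, either edge may be prescribed. Deleting the two edges and adding the link $v(v+t)$ leaves a path from $u$ to $u'$. Give the new cells the cycles $C_X+r$ and $C_{X+t}+r$, and close the path with
\[
(u,\ u+r,\ldots,v+r,\ v+r+t,\ldots,u'+r,\ u').
\]

\smallskip\noindent
\emph{Move III.} Suppose that $X+r+t$ is the only unused cell of the block. Let $e=uv$ be an edge of $C_X$ such that $e$ and $e+t$ lie on $W$ and have the same sense, and $v+t$ and $u+r$ are intact. Deleting $e$ and $e+t$ and adding $v(v+t)$ leaves a path from $u$ to $u+t$. Let $v'$ precede $u+r$ on this path. Adding $u(u+r)$ and deleting $v'(u+r)$ gives a path from $v'$ to $u+t$. Give the new cell the cycle $C_{X+r}+t$, and close the path with
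\[
(v',\ v'+t,\ldots,u+r+t,\ u+t).
\]
\end{construction}

We also use the moves with $r$ or $t$ replaced by its negative, and with the roles of the two orbits exchanged. In every move each cell of the block loses exactly one edge, a link is inserted along each of the four sides of the block, and no link is deleted. In particular, after any move the tour has at least two outer edges.

\begin{lemma}
\label{le:moveII}
Suppose that the used cells $X$ and $X+t$ have each lost at most two edges. Then a vertex $v$ as required in Move~II exists in each of the following cases:
\begin{itemize}
\item[(a)] one of the two cells has lost just one edge, and $W$ contains a link $z(z+t)$ with $z$ in $X$;
\item[(b)] $|B|\ge3$.
\end{itemize}
\end{lemma}

\begin{proof}
In case (a), each of $z$ and $z+t$ lies on a lost edge, so any inner vertex $v\ne z$ of $X$ will do. In case (b), if no inner vertex of $X+t$ lies on two lost edges, take any intact inner vertex of $X$. Otherwise $X+t$ has at least two intact inner vertices, while at most one inner vertex of $X$ lies on two lost edges.
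\end{proof}

\begin{proposition}
\label{pro:rectangle}
Under Assumption~\ref{ass:cells}, if one of $r$ and $t$ does not generate $Q$, then $\la B,r,t\ra$ is good.
\end{proposition}

\begin{proof}
By symmetry assume that $r$ does not generate $Q$. Let $k$ be its order in $Q$ and let $h=|Q|/k$, so that $k,h\ge2$. The cells $(i,j)=ir+jt+B$, with $0\le i<k$ and $0\le j<h$, form a rectangle. We cover it by a tour, using only blocks inside the rectangle.

By a \emph{step} we mean shifting the current block by one unit and adding its two new cells by Move~II. The two old cells form a side of the preceding block, so they are joined by a link, and at least one of them has lost just one edge. In the sequences of steps below the other has been in at most two blocks. Thus Lemma~\ref{le:moveII}(a) permits each step.

Suppose that $h$ is even. Start with a Hamilton cycle of $(0,0)$ and apply Move~I. Step to the right end of the rectangle, then twice up, then to the left end, then twice up, and so on. This covers the rectangle. The case of even $k$ is symmetric.

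Suppose that $k$ and $h$ are odd. We first cover the $3\times3$ square with center $X=(1,1)$. Let $w_0,z_0,w_1,z_1,w_2$ be consecutive vertices of a Hamilton cycle $C_X$, with the $w_i$ outer. (If $|B|=2$, then $w_2=w_0$.) Starting with the tour $C_X$, proceed as follows.
\begin{enumerate}
\item Apply Move~I to the edge $w_0z_0$, adding $(0,1)$, $(0,2)$ and $(1,2)$.
\item Apply Move~II at the intact vertices $w_1-r$ and $w_1$, adding $(0,0)$ and $(1,0)$. Let $X$ lose $z_0w_1$.
\item Apply Move~II at the intact vertices $z_1-t$ and $z_1$, adding $(2,0)$ and $(2,1)$. Let $X$ lose $z_1w_2$.
\item Now $e=w_1z_1$ and $e+t$ lie on the tour, and $z_1+t$ and $w_1+r$ are intact. The cells $(0,2)$ and $(1,2)$ have not been altered since the first move. Replacing that move by its twisted form if necessary, we make $e$ and $e+t$ have the same sense. Move~III then adds $(2,2)$.
\end{enumerate}
Each of the pairs $\{(2,1),(2,2)\}$ and $\{(0,2),(1,2)\}$ is now joined by a link and consists of cells that have lost one and two edges. So steps can start from both pairs. From the first pair step twice right, once down, twice right, once up, and so on, until the three lowest rows of cells are covered. From the second pair step twice up, to the right end, twice up, to the left end, and so on. As $k-3$ and $h-3$ are even, this covers the rectangle.
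\end{proof}

\begin{proposition}
\label{pro:circulant}
Under Assumption~\ref{ass:cells}, if each of $r$ and $t$ generates $Q$, then $\la B,r,t\ra$ is good.
\end{proposition}

\begin{proof}
Replacing $t$ by $-t$ if necessary, we identify $Q$ with $\ZZ_N$ so that $r=1$ and $t=k$, where $2\le k<N/2$.

Start with a Hamilton cycle $C_X$ of the cell $X=k-1$. Apply the twisted Move~I, with $-r$ in place of $r$, to an edge with inner end $z$. This adds the cells $k-2$, $2k-2$ and $2k-1$. The tour arrives at $z$ along $C_X$ and leaves $z+t$ along $C_X+t$ in the same direction. So $e$ and $e+t$ have the same sense for every edge $e$ of $C_X$ not incident with $z$.

Next take $k-2$ steps to the left, by Lemma~\ref{le:moveII}(a). The used cells are now $0,\ldots,2k-1$. Each has lost at most two edges, and the cells $k-1$, $k$ and $2k-1$ have lost just one. The subpath of the tour covering $X$ and $X+t$ is unchanged.

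If $N$ is odd, choose an outer vertex $u$ of $X$ such that $u+r$ is intact, and an edge $e$ of $C_X$ at $u$ not incident with $z$. Move~III then adds the cell $2k$. For either parity of $N$, the used cells are now $0,\ldots,p-1$, where $2k\le p\le N$ and $p\equiv N\pmod2$, and each has lost at most two edges.

Suppose that $|B|\ge3$. For $x=p,p+2,\ldots,N-2$ we add the cells $x,x+1$ by applying Move~II to the cells $x-k,x-k+1$. No cell serves twice as an old cell in this process, so Lemma~\ref{le:moveII}(b) always applies.

Suppose that $|B|=2$, say $B=S=\{0,s\}$. Modulo $B$, the links and spokes form the graph $\GP(N,k)$. A Hamilton cycle of this graph lifts to a walk from $u_0$ to $u_0$ or $u_s$. Each spoke can be lifted in two ways, so we can make the walk end at $u_s$. Together with its translate by $s$ it forms the required cycle.

If $\GP(N,k)$ has no Hamilton cycle, then by Theorem~\ref{the:cyclicI} we have $N\equiv5\pmod6$, and by symmetry we may assume that $k=2$. We have already covered the cells $0,\ldots,4$. For $x=4,7,\ldots,N-4$, Move~I applied in the cell $x$ adds the cells $x+1,x+2,x+3$.
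\end{proof}

\begin{theorem}
\label{the:twospokes}
If $|S|\ge2$, then $\G$ is hamiltonian.
\end{theorem}

\begin{proof}
If $B=A$, apply Theorem~\ref{the:haar}. Otherwise we may assume that there is an $r\in R\setminus B$. If $T\subseteq B$, then Lemma~\ref{le:chords} gives a good subgroup. If there is a $t\in T\setminus B$, then Lemma~\ref{le:parallel} (applied to $t$ or $-t$), Proposition~\ref{pro:rectangle} or Proposition~\ref{pro:circulant} gives one. Now apply Lemma~\ref{le:good}.
\end{proof}

\section{The graphs $I(A;r,t)$}
\label{sec:I}

We now extend Theorem~\ref{the:cyclicI} to noncyclic groups. As in~\cite{BP}, we work with the grid obtained by contracting the spokes. Let $p=|A:\la r\ra|$ and $q=|A:\la t\ra|$, and assume that $p,q\ge2$. Each of $qr$ and $pt$ generates $K=\la r\ra\cap\la t\ra$.

For integers $x,y$ write $u_{x,y}=u_{xr+yt}$ and $v_{x,y}=v_{xr+yt}$. \emph{Row} $y$ is the cycle of outer edges through the vertices $u_{x,y}$, $x\in\ZZ$, and depends only on $y$ modulo $p$. \emph{Column} $x$ is the cycle of inner edges through the vertices $v_{x,y}$, $y\in\ZZ$, and depends only on $x$ modulo $q$. Increasing $x$ is moving right, and increasing $y$ is moving up.

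The $p$ rows and $q$ columns form a $2$-factor. The \emph{square} $[x,y]$ has as its corners the four elements of $A$ given by $\{x,x+1\}\times\{y,y+1\}$. To \emph{switch} it is to delete the two outer and two inner edges along its sides and insert the spokes at its corners. Switching squares with pairwise disjoint sets of corners gives another $2$-factor. We use two facts.
\begin{itemize}
\item[(F1)] If the four deleted edges lie on four different cycles, then switching merges these cycles. If the two columns were not cut before, the new cycle traverses them in opposite directions.
\item[(F2)] Suppose that the two columns were not cut before and that the two outer edges lie on one cycle. Switching joins the left ends of these edges through column $x$, and their right ends through column $x+1$. If the cycle traversed the two edges in the same direction, the result is one cycle. Otherwise it is two cycles, one through each column. The same holds with rows and columns exchanged.
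\end{itemize}

For $i\le p$ and $j\le q$, an \emph{$(i,j)$-configuration} is a set of disjoint squares that meet only the rows $0,\ldots,i-1$ and the columns $0,\ldots,j-1$, and whose switching turns these rows and columns into one cycle. We call these rows and columns \emph{used}. A $(p,q)$-configuration yields a Hamilton cycle. A square with two unused rows or two unused columns is automatically disjoint from the squares of a configuration.

Suppose that $j<q$, and let $y$ be an integer such that row $y$ is used. The path $(u_{j-1,y},\ldots,u_{q,y})$ lies on the cycle. Having oriented the cycle, we call the direction in which this path is traversed the \emph{direction} of $y$.

\begin{lemma}
\label{le:extend}
Provided that the resulting parameters do not exceed $p$ and $q$, the following hold.
\begin{itemize}
\item[(i)] There is a $(2i,2i)$-configuration for every $i\ge1$.
\item[(ii)] An $(i,j)$-configuration extends to an $(i+1,j+2)$-configuration and to an $(i+2,j+1)$-configuration.
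\item[(iii)] If some $y$ and $y+1$ have the same direction, it extends to an $(i,j+2)$-configuration.
\item[(iv)] If $i\ge3$ and some $y$ and $y+1$ have opposite directions, it extends to an $(i,j+4)$-configuration.
\end{itemize}
After (i), after the first extension in (ii), and after (iii) or (iv), some two consecutive integers have opposite directions, unless all columns are used.
\end{lemma}

\begin{proof}
For (i) start with $[0,0]$. To pass from $2i$ to $2i+2$, switch $[2i-2,2i]$. Its columns have opposite directions by (F1), so by (F2) we get two cycles, one through each new row. By (F1), switching $[2i,2i]$ merges them with two new columns.

For (ii) switch $[j,i-1]$ or $[j-1,i]$ and use (F1). For (iii) switch $[j,y]$ and use (F2).

In (iv), one of the rows $y-1$ and $y+2$ is a third used row, say $y+2$. Switching a square on $y,y+1$ in two of the four new columns gives two cycles. The parts of row $y+1$ immediately to the left and to the right of this square lie on different cycles, while the part of row $y+2$ in these four columns lies on one of them. So on one side of the first square, a second square on $y+1,y+2$ satisfies (F1). We allot the columns $j,j+1$ and $j+2,j+3$ to the two squares in the corresponding order.

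In each case of the last assertion, the last used column meets only one square, say on $y,y+1$. It joins the two paths defining the directions of $y$ and $y+1$ at their left ends, so these directions are opposite.
\end{proof}

Suppose that $i=p$ is odd and that all the squares are of the form $[x,y]$ with $0\le x\le j-2$ and $0\le y\le p-2$. This is so if only (i) and (ii) have been used. Then all deleted edges of row $0$ lie on the path $(u_{0,0},\ldots,u_{j-1,0})$, so $0$ and $p$ have the same direction. As $p$ is odd, the hypothesis of (iii) holds.

\begin{theorem}
\label{the:I}
The graph $I(A;r,t)$ is hamiltonian unless it is exceptional.
\end{theorem}

\begin{proof}
By Theorem~\ref{the:cyclicI} we may assume that $A$ is not cyclic. Then $A$ has a quotient $\ZZ_\ell\times\ZZ_\ell$ for some prime $\ell$, and $\ell$ divides both $p$ and $q$. We may exchange rows and columns at will.

\smallskip\noindent
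{\sc Case 1:} $p$ and $q$ are even.\\
If $p=2$, the paths $(u_{x,0},v_{x,0},v_{x,1},u_{x,1})$ partition the vertex set. Their number is the order of $r$, which is even. Joining consecutive ones alternately in rows $0$ and $1$ gives a Hamilton cycle. The case $q=2$ is symmetric.

For the other values we show that, whatever the parities of $p$ and $q$, an $(i,j)$-configuration exists for all even $i,j$ with $4\le i\le p$ and $4\le j\le q$. By symmetry let $i\le j$. Lemma~\ref{le:extend}(i) gives the parameters $(i,i)$, and two applications of (ii) to $(i-2,i-2)$ give $(i,i+2)$. Repeated use of (iv) on one of these gives $(i,j)$.

\smallskip\noindent
{\sc Case 2:} $p$ is odd and $q$ is even.\\
Here $\ell$ is odd, so $q\ge6$. If $p\ge5$, apply (ii) to a $(p-1,q-2)$-configuration from Case~1. If $p=3$, pass from $(2,2)$ to $(3,4)$ by (ii), apply (iii) once if $q\equiv2\pmod4$, and finish with (iv).

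\smallskip\noindent
{\sc Case 3:} $p$ and $q$ are odd and $5\le p\le q$.\\
By (i) and (ii) we obtain $(p-3,p-3)$, then $(p-1,p-2)$, and then $(p,p)$. Apply (iii) once if $q-p\equiv2\pmod4$, and finish with (iv).

\smallskip\noindent
{\sc Case 4:} $p=3$, $q$ is odd and $qr+3t=0$.\\
Follow row $0$ to the right from $u_{q-2,0}$ to $u_{0,0}=u_{q,3}$. Then go around the whole of column $q$, row $2$, column $q-1$, row $1$ and column $q-2$, in this order. The spokes used are those at
\[
(q,3),\ (q,2),\ (q-1,2),\ (q-1,1),\ (q-2,1),\ (q-2,0).
\]
This cycle misses only the columns $1,\ldots,q-3$ and the vertices $u_{1,0},\ldots,u_{q-3,0}$. For each odd $x$ with $1\le x\le q-4$, replace its edge $u_{x,1}u_{x+1,1}$ by the path
\[
(u_{x,1},\ v_{x,1},\ldots,v_{x,0},\ u_{x,0},\ u_{x+1,0},\ v_{x+1,0},\ldots,v_{x+1,1},\ u_{x+1,1}),
\]
which goes around the columns $x$ and $x+1$. We obtain a Hamilton cycle.

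\smallskip\noindent
{\sc Case 5:} $p=3$, $q$ is odd and $qr+3t\ne0$.\\
Since both $qr$ and $3t$ generate $K$, the elements $0$, $-qr$ and $3t$ of $K$ are distinct. It follows that the squares $[0,0]$, $[1-q,-1]$ and $[0,3]$ are disjoint. We switch them in this order.

The first switch gives a cycle that runs right along row $0$, down column $0$, left along row $1$ and up column $1$. The second gives two cycles. One of them, $X$, runs right from $u_{1,0}$ to $u_{1-q,0}$ and then up from $v_{1-q,0}$ to $v_{1,0}$. The other, $Y$, runs up from $v_{1,1}$ to $v_{1-q,-1}$, left along row $2$, down column $2$, right from $u_{2-q,0}$ to $u_{0,0}$, down column $0$, and left along row $1$.

As $3t\ne0,-qr$, the edge $u_{0,3}u_{1,3}$ lies on $X$, while $Y$ traverses the edges $v_{1,3}v_{1,4}$, $v_{0,4}v_{0,3}$ and $u_{1,4}u_{0,4}$ in this order and in these directions. The third switch therefore gives the single cycle
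\[
(v_{1,4},\ldots,v_{0,4},\ u_{0,4},\ldots,v_{1,3},\ u_{1,3},\ldots,u_{0,3},\ v_{0,3},\ldots,u_{1,4}),
\]
in which the third dotted part follows $X$ and the others follow $Y$. So we have a $(3,3)$-configuration in which row $0$ is traversed to the right throughout, and rows $1$ and $2$ to the left. If $q>3$, the hypotheses of both (iii) and (iv) hold. Apply (iii) once if $q\equiv1\pmod4$, and finish with (iv).
\end{proof}

\section{The classification}
\label{sec:main}

We are ready to solve Problem~\ref{pro:main}.

\begin{theorem}
\label{the:main}
Let $\G$ be a connected regular graph admitting a semiregular abelian group of automorphisms with two orbits. Then $\G$ is hamiltonian if and only if it is isomorphic neither to $K_2$ nor to a generalized Petersen graph $\GP(n,2)$ with $n\equiv5\pmod6$.
\end{theorem}

\begin{proof}
Clearly $K_2$ is not hamiltonian, and neither are the other listed graphs, by Theorem~\ref{the:cyclicI}. Let $\G=\BC(A;R,S,T)$ be any other graph. By Theorem~\ref{the:twospokes} we may assume that $S=\{0\}$. Then $R\ne\emptyset$, as $\G\not\cong K_2$, and if $|R|=1$, then $\G$ is a cycle. So let $|R|=|T|\ge2$. By Lemma~\ref{le:good} it suffices to find a good subgroup. Let $r\in R$ and $t\in T$. We make two observations.
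\begin{itemize}
\item[(a)] If $r$ and $t$ are distinct involutions, then $\la r,t\ra$ is good. Indeed, the corresponding edges and the spokes form an $8$-cycle with two outer edges.
\item[(b)] If neither is an involution and $I(\la r,t\ra;r,t)$ is not exceptional, then $\la r,t\ra$ is good. This follows from Theorem~\ref{the:I}, since each of the at least three outer vertices lies on an outer edge of the Hamilton cycle.
\end{itemize}

Suppose first that one of $R$ and $T$, say $R$, consists of involutions. Let $r_1,r_2\in R$ be distinct and let $t\in T$. If $t$ is an involution, then (a) applies. If $t$ has even order at least $4$, choose $r\in\{r_1,r_2\}$ outside $\la t\ra$. Joining the paths $(v_x,u_x,u_{x+r},v_{x+r})$, $x\in\la t\ra$, by inner edges alternately at their two ends shows that $\la r,t\ra$ is good. If $t$ has odd order $n$, then the edges given by $r_1,r_2,\pm t$ and the spokes form, on $\la r_1,r_2,t\ra$, a copy of $I(\ZZ_4\times\ZZ_n;(1,0),(0,1))$. This graph is not exceptional, so $\la r_1,r_2,t\ra$ is good, as in (b).

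We may now choose $r\in R$ and $t\in T$ that are not involutions. Let $A_0=\la r,t\ra$. By (b) we may assume that $I(A_0;r,t)$ is exceptional, so that $A_0=\la r\ra=\la t\ra$ has odd order. Since $\G$ is not this graph, there are $r'\in R\setminus\{\pm r\}$ and $t'\in T\setminus\{\pm t\}$.

Suppose that one of them, say $r'$, is not an involution. If $r'\notin A_0$, then (b) applies to $r'$ and $t$. If $r'\in A_0$, then Theorem~\ref{the:CQ} gives a path of outer edges from $u_0$ to $u_t$ through all the $u_x$ with $x\in A_0$. We close it with the path $(v_t,v_{2t},\ldots,v_0)$, so $A_0$ is good.

Finally, suppose that $r'$ and $t'$ are both involutions. By (a) we may assume that $r'=t'$. Joining the ends of the path $(u_r,u_{2r},\ldots,u_0,v_0,v_t,\ldots,v_{-t})$ to those of its translate by $r'$ shows that $\la A_0,r'\ra$ is good.
\end{proof}

For cyclic groups, Theorem~\ref{the:main} is the conjecture of~\cite{BPZ1,BPZ2}. For vertex-transitive graphs it takes the following form.

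\begin{corollary}
\label{cor:cayley}
Apart from $K_2$ and the Petersen graph, every connected vertex-transitive graph admitting a semiregular abelian group of automorphisms with two orbits is hamiltonian. In particular, every connected Cayley graph of order at least $3$ on a group with an abelian subgroup of index $2$ is hamiltonian.
\end{corollary}

\begin{proof}
By~\cite{FGW}, the graph $\GP(n,k)$ is vertex-transitive only if $k^2\equiv\pm1\pmod n$ or $(n,k)=(10,2)$. So the Petersen graph is the only vertex-transitive exceptional graph, and it is not a Cayley graph. A subgroup of index $2$ acts semiregularly, with two orbits, on any Cayley graph of the group.
\end{proof}

The directed statement for dihedral groups follows from the undirected one by an argument going back to Witte~\cite{Wit}. We include it for completeness.

\begin{corollary}
\label{cor:directed}
Every connected Cayley digraph on a generalized dihedral group has a directed Hamilton cycle.
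\end{corollary}

\begin{proof}
The digraph consists of a graph $H(A;S)$, with each edge directed both ways, and arcs $u_x\to u_{x+r}$ and $v_{x+r}\to v_x$, where $r$ ranges over a set $R$ with $\la R,S\ra=A$. Let $B=\la S\ra$. By Theorem~\ref{the:haar} each cell has a directed Hamilton cycle, which is a directed $2$-cycle if $B=0$. The Cayley digraph of the abelian group $A/B$ with respect to $R$ has a directed Hamilton path~\cite{HS}, and we add the cells in the order given by this path.

Suppose that the current cycle contains an arc $u\to v$, with $u$ outer, of a directed Hamilton cycle $C$ of the last cell, and that the next cell is reached by adding $r$. Replace this arc by the path $(u,u+r,\ldots,v+r,v)$ that follows the reverse of $C+r$. Its first arc in the new cell again runs from an outer to an inner vertex, so the process continues.
\end{proof}

\section{Concluding remarks}
\label{sec:concluding}

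We have not answered the question from~\cite{Als21} of whether every honeycomb toroidal graph is Hamilton-laceable. Section~\ref{sec:haar} shows that Hamilton cycles in Cayley graphs on dihedral groups do not depend on it. The weaker property $D+D=A$ suffices, and it is supplied by a honeycomb toroidal subgraph whose group $A^*$ is not a subgroup of $A$.

It is natural to ask what happens for abelian groups with more orbits. New exceptions appear, since the Coxeter graph has a semiregular cyclic group with four orbits. A suitable next case is the family $\mathcal{X}_a(m,n,k,\ell)$ of~\cite{AS}. There the matching between two consecutive cycles need not respect their cyclic orders, so the construction in Lemma~\ref{le:half} is no longer available for an arbitrary set of entry vertices.

\end{document}
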